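\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defin}{Definition}
\theoremstyle{remark}
\newtheorem*{rmks*}{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Rigidity and classification of ancient solutions of expansive curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the closed convex ancient solutions of the inverse mean curvature flow in $\R^{n+1}$. They correspond bijectively to the pairs $(K,f)$, where $K$ is a compact convex set of dimension at most $n-1$ and $f$ is a positive concave function on its relative interior such that $f/\dist(\cdot,\partial K)\to\infty$ at the boundary. A similar classification holds for other speeds of degree one. For other flows, including those by any negative power of the Gauss curvature or by large negative powers of the mean curvature, we prove instead that all closed convex ancient solutions are round. Finally, for $n\geq2$ and every monotone speed, we remove the embeddedness assumption from the theorem of Risa and Sinestrari on solutions coming out of a point.
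\end{abstract}

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\geq 2$. We study families of immersions $\varphi:M\times(T_0,T_1)\to\R^{n+1}$ which satisfy
\begin{equation}\label{flow}
\frac{\partial\varphi}{\partial t}=\frac{\nu}{F},
\end{equation}
where $\nu$ is the unit normal and $F$ is a positive, symmetric, increasing function of the principal curvatures. The model case is the inverse mean curvature flow, $F=H$. A solution is called ancient if $T_0=-\infty$.

Risa and Sinestrari \cite{RS} proved that, for any such $F$, an embedded solution which converges to a point as $t\downarrow T_0$ consists of round spheres. They pointed out that a nonspherical convex ancient solution would therefore have to come out of a larger set, such as a segment, and that no compact nonspherical example was known. In this paper we drop the assumption that the backward limit is a point. The outcome depends strongly on the speed.

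For a large class of speeds of degree one we find all closed convex ancient solutions (Theorem \ref{classif} and Corollary \ref{cor2}). When $F=H$ the result is as follows. Each solution comes out of a compact convex set $K$ of some dimension $k\leq n-1$, and for $t\to-\infty$ it encloses approximately the region
\[
\{(x,y)\in K\times\R^{n-k+1}:\ |y|<e^{t/(n-k)}f(x)\},
\]
where $f$ is positive and concave. The pair $(K,f)$ determines the solution, and a given pair occurs if and only if $f(x)/\dist(x,\partial K)\to\infty$ as $x\to\partial K$. The spheres are the case $k=0$. Already a segment in $\R^3$ is the backward limit of an infinite-dimensional family of solutions.

For many other speeds, the assumption in \cite{RS} is superfluous for convex ancient solutions. Theorem \ref{rigid} gives a criterion for this which involves only the growth of $F$, and requires neither homogeneity nor concavity. It implies that every closed ancient solution is round when $F$ is any positive power of the Gauss curvature. It also implies that every closed convex ancient solution is round when $F=H^\alpha$ with $\alpha\geq 3n$ (Corollary \ref{cor1}). In addition, Theorem \ref{point} shows that the result of \cite{RS} holds for immersed hypersurfaces, with no further condition on $F$; this is false for curves. We do not classify nonconvex ancient solutions in general, and we leave open the case $F=H^\alpha$ with $1<\alpha<3n$. The value $3n$ is not claimed to be optimal.

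The earlier uniqueness results known to us for closed solutions of \eqref{flow} all characterize the sphere. Besides \cite{RS}, they concern weak solutions of the inverse mean curvature flow in $\R^{n+1}\setminus\{0\}$ \cite{HI1}, homothetic solutions \cite{CCF,DLW} and self-conformal solutions \cite{CFW}. The reflection method of Chow and Gulliver \cite{CG}, on which \cite{RS} is based, has recently been developed in hyperbolic space in \cite{BEM}. To our knowledge, the solutions constructed here are the first closed nonspherical ancient solutions of the inverse mean curvature flow in $\R^{n+1}$. The picture is quite different for contracting flows. The noncollapsed ancient ovals of the mean curvature flow form finite-dimensional families, see \cite{ADS,CDZ}, and nonspherical convex ancient solutions also exist for high powers of the curvature \cite{RS2}.

In our proofs, reflection only provides the rotational symmetry about the plane of $K$. The main question is whether a solution can detach from the relative boundary of $K$, and we answer it by means of singular barriers. The idea comes from work on the inverse mean curvature flow: conical solutions were used by Daskalopoulos and Huisken \cite{DH} and by Choi and Daskalopoulos \cite{CD}, and Choi and Hung \cite{CH} showed that conical points of a convex hypersurface persist for a definite time. Our construction also relies on the long time existence theorem of Urbas \cite{U1}.

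\section{Rigidity of immersed solutions coming out of a point}

Throughout the paper $F$ is smooth and symmetric on an open, convex, symmetric cone $\Gamma\subset\R^n$ containing $(1,\dots,1)$, and
\begin{equation}\label{hyp}
F>0,\qquad \dot F^i:=\frac{\partial F}{\partial\lambda_i}>0\quad (i=1,\dots,n)\qquad\text{on }\Gamma.
\end{equation}
Since $\Gamma$ is convex, $F(\lambda)\geq F(\lambda')$ whenever $\lambda,\lambda'\in\Gamma$ and $\lambda_i\geq\lambda_i'$ for all $i$.

A solution of \eqref{flow} is a smooth family of immersions, with a smooth unit normal field $\nu$, whose principal curvatures (the eigenvalues of $d\nu$) lie in $\Gamma$. We write $M_t=\varphi(M,t)$. The solution is \emph{embedded} if each $\varphi(\cdot,t)$ is an embedding and $\nu$ points out of the bounded open set $\Omega_t$ enclosed by $M_t$. In this case $\overline\Omega_s\subset\Omega_t$ for $s<t$, and we often identify the solution with the family $\Omega_t$.

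\begin{defin}
The \emph{core} of an embedded solution is the set $K=\bigcap_t\Omega_t$. An immersed solution \emph{comes out of a point} if $\liminf_{t\downarrow T_0}\diam M_t=0$, where the diameter is taken in $\R^{n+1}$.
\end{defin}

\begin{rmks*}~
\begin{enumerate}
\item Since $K=\bigcap_t\overline\Omega_t$, the core is compact and nonempty, and $\overline\Omega_t\to K$ in the Hausdorff distance as $t\downarrow T_0$. Thus an embedded solution comes out of a point exactly when its core is a point, in agreement with \cite{RS}.
\item Immersed curves can come out of a point without being round; compare \cite{U2}. The small oscillations of $h''+h=h^{3/4}$ about $h=1$ have a period which depends continuously on the amplitude and tends to $4\pi$. Hence some nonconstant positive solution has period in $2\pi\mathbb Q$. It is the support function of a closed, locally convex, noncircular curve $\gamma$, and $(-t/3)^{-3}\gamma$ moves by \eqref{flow} with $F=\lambda^{4/3}$. So the assumption $n\geq2$ is needed in the next theorem.
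\end{enumerate}
\end{rmks*}

\begin{thm}\label{point}
Let $n\geq2$ and let $F$ satisfy \eqref{hyp}. Every closed immersed solution of \eqref{flow} which comes out of a point is embedded and consists of concentric round spheres.
\end{thm}

We shall repeatedly use the following elementary \emph{contact principle}. Consider two moving regions whose boundaries are smooth near $(X,t_*)$ and pass through $X$ at time $t_*$. Suppose that, near $X$ and for $t\leq t_*$, the first region is contained in the second. Then at $(X,t_*)$ their ordered principal curvatures and their outward normal velocities satisfy
\begin{equation}\label{contact}
\lambda_i\geq\lambda_i',\qquad V\geq V'.
\end{equation}
The next lemma is not new: (i) is the comparison principle, and (ii) is what the reflection argument of \cite{CG,RS} gives for a general core. We include a short proof.

\begin{lem}\label{refl}
\emph{(i)} If two embedded solutions satisfy $\Omega_s\subset\Omega'_s$, then $\Omega_t\subset\Omega_t'$ for all $t\geq s$.

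\emph{(ii)} An embedded solution is symmetric about every hyperplane which contains its core. In particular, if the core is a point, then the $M_t$ are spheres centered at that point.
\end{lem}

\begin{proof}
(i) For $\varepsilon>0$ let $\tau(t)=t+\varepsilon(1+t-s)$. The inclusion $\overline\Omega_t\subset\Omega'_{\tau(t)}$ holds for $t=s$. At a first time when it fails, \eqref{contact} gives
\begin{equation}\label{absurd}
\frac1{F(\lambda)}\geq\frac{1+\varepsilon}{F(\lambda')}\geq\frac{1+\varepsilon}{F(\lambda)},
\end{equation}
which is absurd. Now let $\varepsilon\to0$.

(ii) Let the hyperplane be $\Pi=\{\la X,e\ra=0\}$. Fix $b>0$, and take any $s$ so close to $T_0$ that $\overline\Omega_s\subset\{\la X,e\ra<b\}$. Let $A_t$ be the mirror image of $\overline\Omega_t\cap\{\la X,e\ra\geq b\}$ in the hyperplane $\{\la X,e\ra=b\}$, so that $A_s=\emptyset$. We claim that $A_t\subset\Omega_{\tau(t)}$ for $t\geq s$. At a first time when this fails there is a point of $A_t$ on $M_{\tau(t)}$. This point is not on the mirror, because $\overline\Omega_t\subset\Omega_{\tau(t)}$. Hence the contact principle applies to the reflected solution, and we obtain \eqref{absurd} again.

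Letting $\varepsilon\to0$ and then $b\to0$, we find that the reflection in $\Pi$ maps $\overline\Omega_t\cap\{\la X,e\ra>0\}$ into $\overline\Omega_t$. The same holds with $-e$ in place of $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{point}]
Since the speed never vanishes, the map $\varphi:M\times(T_0,T_1)\to\R^{n+1}$ is a local diffeomorphism. We shall show that it is injective for early times, by a covering argument of the kind used in global inversion theorems.

Choose $t_i\downarrow T_0$ and closed balls $B_i\supset M_{t_i}$ with radii $r_i\to0$. For $i<j$ the set $S=\varphi(M\times[t_j,t_i])$ is compact and connected, and $\partial S\subset B_i\cup B_j$ because $\varphi$ is open. The complement of $B_i\cup B_j$ is connected and unbounded, so $S\subset B_i\cup B_j$. The two balls must then intersect, and $\diam S\leq2(r_i+r_j)$. Thus $\diam\varphi(M\times(T_0,t_i])\leq 2r_i$, and $\varphi(\cdot,t)$ converges uniformly to a point as $t\downarrow T_0$. We take this point as the origin.

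The set $E=\varphi^{-1}(0)$ is closed and discrete, hence countable. So there are a time $t'$ and an open ball $B$ centered at $0$ with $B\cap M_{t'}=\emptyset$. On the set
\[
U=\{(p,t):\ t<t',\ \varphi(p,t)\in B\setminus\{0\}\}
\]
the local diffeomorphism $\varphi:U\to B\setminus\{0\}$ is proper, and is therefore a covering map. As $n+1\geq3$, the punctured ball is simply connected, so $\varphi$ is injective on each component of $U$.

Choose $t''<t'$ such that $N=M\times(T_0,t'')$ is mapped into $B$. Then $N\setminus E$ is a connected subset of $U$, and $\varphi$ is injective on it. It is also injective on $N$, since two distinct points of $E\cap N$ would have disjoint neighbourhoods with the same image. Hence $\varphi(\cdot,t)$ is an embedding for $t<t''$. Moreover, by openness, the maximum of $|\varphi|$ on $M\times(T_0,t]$ is attained at time $t$. At that point $\la\partial_t\varphi,\varphi\ra\geq0$, which shows that $\nu$ is the outer normal.

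Let $(T_0,T)$ be the largest interval on which the solution is embedded. By Lemma \ref{refl}(ii), on this interval the $M_t$ are spheres centered at $0$, and $\varphi/|\varphi|$ is a diffeomorphism from $M$ to $\mathbb S^n$ which does not depend on $t$. If $T<T_1$, then $\varphi(\cdot,T)$ is also an embedding with outer normal $\nu$, and this remains true for a short time after $T$. Therefore $T=T_1$.
\end{proof}

\section{Rigidity of convex ancient solutions}

From now on we assume that $\Gamma$ contains the positive cone $\Gamma_+$. A \emph{convex ancient solution} is an embedded solution on $(-\infty,T_1)$ such that every $\Omega_t$ is convex. Its core $K$ is convex and has no interior points. Indeed, if $K$ contained a ball of radius $r$, then by comparison $\Omega_t$ would contain a ball of radius $(t-s)/F(1/r,\dots,1/r)$ for every $s<t$.

Let $k=\dim K\leq n$ and $m=n-k$. We choose coordinates $(x,y)\in\R^k\times\R^{m+1}$ such that $K\subset\R^k$ and the origin lies in the relative interior $K^\circ$ of $K$. For $k\geq1$ we fix $\delta_0>0$ and $R>0$ such that
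\begin{equation}\label{radii}
\{x\in\R^k:|x|\leq\delta_0\}\subset K,\qquad R=\max_K|x|.
\end{equation}
By Lemma \ref{refl}(ii) the solution is invariant under the action of $O(m+1)$ on $y$. Hence
\[
\Omega_t=\{(x,y):\ x\in D_t,\ |y|<\rho(x,t)\},
\]
where $D_t\supset K$ is open and convex in $\R^k$, and $\rho$ is smooth, positive, concave in $x$ and increasing in $t$. Put $v=\sqrt{1+|D\rho|^2}$. Where $y\neq0$, the principal curvatures of $M_t$ are $1/(\rho v)$, repeated $m$ times, and $k$ numbers $\kappa_i$ between $0$ and the operator norm of $D^2\rho$. The flow becomes
\begin{equation}\label{rhoeq}
\rho_t=\frac{v}{F\big(\frac1{\rho v},\dots,\frac1{\rho v},\kappa_1,\dots,\kappa_k\big)}.
\end{equation}
We write $F_k(a,b)=F(a,\dots,a,b,\dots,b)$, where $b$ occurs $k$ times. For $r,\mu>0$, monotonicity gives
\begin{equation}\label{lower}
\rho_t\geq\frac1{F_k(1/r,\mu)}\qquad\text{wherever }\rho\geq r\text{ and }D^2\rho\geq-\mu I .
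\end{equation}

\begin{defin}
Given $\theta\in(0,1)$, we set $\psi_k(r)=F_k(1/r,r^\theta)$ for $0\leq k\leq n$. For $p>1$ we set
\[
C(p)=\frac{2p}{p-1}\left(\frac{p+1}{p-1}\right)^{p}.
\]
\end{defin}

\begin{rmks*}~
\begin{enumerate}
\item The number $1/\psi_k(r)$ is the speed of a slightly bent cylinder $\mathbb S^{m}_r\times\R^k$. It was observed in \cite{RS} that there are no closed embedded ancient solutions if $\psi_0$ is integrable near $0$.
\item The function $C(p)$ is decreasing, and $C(6)<19<e^3$.
\end{enumerate}
\end{rmks*}

\begin{thm}\label{rigid}
Let $F$ satisfy \eqref{hyp} and let $1\leq k\leq n$. Suppose that, for some $\theta\in(0,1)$, one of the following conditions holds:
\begin{enumerate}
\item[\emph{(a)}] $\int_0^1\psi_k(r)\,dr<\infty$;
\item[\emph{(b)}] $C(p)\limsup_{r\to0}r^p\psi_k(r)<\liminf_{r\to0}r^p\psi_{k-1}(r)$ for some $p>1$.
\end{enumerate}
Then no convex ancient solution of \eqref{flow} has a core of dimension $k$. If the hypothesis holds for each $k=1,\dots,n-1$, then every convex ancient solution consists of round spheres.
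\end{thm}

Let $\sigma_j$ be the $j$-th elementary symmetric polynomial, with $\sigma_0=1$. Our main examples are the speeds
\begin{equation}\label{quot}
F=\left(\frac{\sigma_j}{\sigma_l}\right)^{\frac{\alpha}{j-l}}\ \text{ on }\Gamma=\{\sigma_1,\dots,\sigma_j>0\},\qquad 0\leq l<j\leq n,\quad\alpha>0 .
\end{equation}

\begin{cor}\label{cor1}
Let $F$ be given by \eqref{quot}.
\begin{enumerate}
\item[\emph{(i)}] The core of a convex ancient solution has dimension at most $n-j$.
\item[\emph{(ii)}] If $j=n$, every closed immersed ancient solution consists of round spheres.
\item[\emph{(iii)}] If $\alpha\geq3n$, every convex ancient solution consists of round spheres.
\end{enumerate}
\end{cor}

Under condition (a) a thin solution thickens in bounded time, and so cannot be ancient. Under condition (b) it is too slow near $\partial K$ to detach from the core. Both arguments start from an estimate of the thickness $\omega(t)=\max_{\overline\Omega_t}|y|$, which tends to $0$ as $t\to-\infty$.

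\begin{lem}\label{thick}
Consider a convex ancient solution with $k\geq1$. For every $q>1$ and every sufficiently small $r_*>0$ there is a time $t_*$ such that
\[
t_*-t\leq q^2\int_{\omega(t)/q^2}^{r_*}\psi_k(r)\,dr\qquad\text{for all }t<t_*.
\]
\end{lem}

\begin{proof}
For $r>0$ define $\delta(r),\tau(r)>0$ by
\[
\delta(r)^2=2(q-1)\,r\,(r/q)^{-\theta},\qquad \tau(r)=q(q-1)\,r\,F_k\big(1/r,(r/q)^\theta\big).
\]
On $[r/q,r]$ we have $\psi_k\geq F_k(1/r,(r/q)^\theta)$, and therefore
\begin{equation}\label{taub}
\tau(r)\leq q^2\int_{r/q}^r\psi_k .
\end{equation}
Suppose that $\rho(\cdot,s)>r$ on a closed ball $\overline B_{\delta(r)}(x_0)\subset D_s$ and that $s+\tau(r)<T_1$. We claim that
\begin{equation}\label{step}
\rho(x_0,s+\tau(r))>qr .
\end{equation}
To see this, compare $\rho$ on this ball, for $s\leq t\leq s+\tau(r)$, with
\[
b(x,t)=r+(q-1)\,r\,\frac{t-s}{\tau(r)}\left(1-\frac{|x-x_0|^2}{\delta(r)^2}\right).
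\]
We have $\rho>b$ on the parabolic boundary. At a first point where $\rho=b$, we would have $\rho\geq r$, $D^2\rho\geq D^2b\geq-(r/q)^\theta I$ and $\rho_t\leq b_t\leq 1/\big(qF_k(1/r,(r/q)^\theta)\big)$. This contradicts \eqref{lower}, and \eqref{step} follows.

Let $\delta_1=(1-1/q)\delta_0$. Since $\theta<1$, we have $\sum_{i\geq0}\delta(q^{-i}r_*)<\delta_1$ when $r_*$ is small. Choose $t_*$ with $\omega(t_*)<r_*$, and let $t<t_*$. Take a point of $\overline\Omega_t$ with $|y|=\omega(t)$, and form its convex combinations, with weights $1/q$ and $1-1/q$, with the points of the ball in \eqref{radii}. This shows that $\rho(\cdot,t)>r_0:=\omega(t)/q$ on a closed ball of radius $\delta_1$.

Let $r_i=q^ir_0$, and let $N$ be the first index with $r_N\geq r_*$. Suppose that $t+\sum_{i<N}\tau(r_i)\leq t_*$. Then we can apply \eqref{step} successively with $r=r_0,\dots,r_{N-1}$, each time decreasing the radius of the ball by $\delta(r_i)$. Since $\sum_{i<N}\delta(r_i)<\delta_1$, we obtain $\omega(t_*)>r_N\geq r_*$, a contradiction. Hence $t_*-t<\sum_{i<N}\tau(r_i)$, and we conclude by \eqref{taub}.
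\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Suppose that there is a convex ancient solution with a core of dimension $k$. Condition (a) contradicts Lemma \ref{thick} as $t\to-\infty$.

Assume (b). We can choose $A_0,B>0$ and $q>1$ such that $\psi_k(r)\leq A_0r^{-p}$ and $\psi_{k-1}(r)\geq Br^{-p}$ for all small $r$, and such that $A:=q^{3p-1}A_0$ satisfies
\begin{equation}\label{gap}
C(p)A<B .
\end{equation}
Take $r_*,t_*$ as in Lemma \ref{thick}, with $r_*$ so small that both bounds hold on $(0,r_*]$. The lemma gives $(p-1)(t_*-t)\leq q^{2p}A_0\,\omega(t)^{1-p}$, that is,
\begin{equation}\label{adef}
\omega(t)\leq\frac{a(t)}q,\qquad\text{where}\quad a(t)=\left(\frac{A}{(p-1)(t_*-t)}\right)^{\frac1{p-1}}.
\end{equation}
Note that $a'=a^p/A$. Let $\gamma=(p-1)/(p+1)$, so that $(1-\gamma)p=1+\gamma$ and $C(p)=(1+\gamma)\gamma^{-p-1}$. For $0\leq z<1$ define
\[
Z(z)=\int_0^z\frac{\xi^\gamma}{\sqrt{1-\xi^{2\gamma}}}\,d\xi .
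\]
This function satisfies
\begin{equation}\label{Zb}
Z(z)\sqrt{1-z^{2\gamma}}\leq\frac{z^{1+\gamma}}{1+\gamma}\leq Z(z).
\end{equation}
Our barriers are the level sets of
\[
\Phi(x,y,t)=|x|+a(t)\,Z\big(|y|/a(t)\big),
\]
which is defined near $\overline\Omega_t$ by \eqref{adef}. Fix $t_0<t_*$ such that, for $t\leq t_0$,
\begin{equation}\label{small}
aZ(1/q)<R,\qquad \frac a\gamma\leq r_*,\qquad\Big(\frac a\gamma\Big)^\theta\leq\frac{\sqrt{1-q^{-2\gamma}}}{2R}.
\end{equation}
The maximum of $\Phi(\cdot,t)$ on $\overline\Omega_t$ is continuous in $t$ and tends to $R$ as $t\to-\infty$. It is always greater than $R$, because $K$ lies in the open set $\Omega_t$. So, for a suitable $R'\in(R,2R)$, there is a first time $t\leq t_0$ at which this maximum equals $R'$. It is attained at a point $X=(x,y)\in M_t$, and $0<|x|<2R$ by \eqref{small}.

Suppose first that $y=0$. Then $|x|=R'$ and $\overline\Omega_t\subset\{|x|\leq R'\}$, so the normal at $X$ is $(x/|x|,0)$. Since $M_t$ is smooth, $\overline\Omega_t$ contains a ball tangent to $M_t$ at $X$. Hence it contains the points $((R'-L|y'|^2)x/|x|,y')$ for some constant $L$ and all small $y'$. By \eqref{Zb}, and since $1+\gamma<2$, we have $\Phi>R'$ at these points when $y'\neq0$ is small. This is impossible.

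Therefore $z:=|y|/a\in(0,1/q]$. Near $X$ the level set $\{\Phi=R'\}$ is smooth, with unit normal $\big(\sqrt{1-z^{2\gamma}}\,x/|x|,\ z^\gamma y/|y|\big)$. Its principal curvatures are
\[
\frac{z^{\gamma-1}}a\ \ (m\text{ times}),\qquad\frac{\gamma z^{\gamma-1}}a\ \ (\text{once}),\qquad\frac{\sqrt{1-z^{2\gamma}}}{|x|}\ \ (k-1\text{ times}).
\]
Set $r=az^{1-\gamma}/\gamma\leq a/\gamma$. The first $m+1$ of these curvatures are at least $1/r$, and the others are at least $r^\theta$ by \eqref{small}. By \eqref{contact}, the speed of $M_t$ at $X$ satisfies
\[
V\leq\frac1{\psi_{k-1}(r)}\leq\frac{r^p}B=\frac{a^pz^{1+\gamma}}{B\gamma^p}.
\]
On the other hand, by \eqref{Zb}, the normal velocity of the level set is
\[
V'=-\frac{\Phi_t}{|D\Phi|}=a'\,\big(zZ'(z)-Z(z)\big)\sqrt{1-z^{2\gamma}}\geq\frac{a^p}A\,\frac{\gamma}{1+\gamma}\,z^{1+\gamma}.
\]
Now $V\geq V'$ gives $B\leq C(p)A$, which contradicts \eqref{gap}.

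Finally, (a) always holds for $k=n$, because $\psi_n$ is bounded on $(0,1)$. So if $k=1,\dots,n-1$ are excluded, the core is a point and Lemma \ref{refl}(ii) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Fix $\theta\in(0,1)$, and evaluate the $\sigma_i$ at the vector with $m=n-k$ entries $1/r$ and $k$ entries $r^\theta$. As $r\to0$, the ratio $\sigma_i/\sigma_{i-1}$ is asymptotic to a positive multiple of $r^{-1}$ if $i\leq m$, and of $r^\theta$ if $i>m$. Hence $\psi_k$ is asymptotic to a positive multiple of $r^{-p_k}$, where
\[
p_k=\alpha\,\frac{N_k-\theta(j-l-N_k)}{j-l},\qquad N_k=\#\{i:\ l<i\leq\min(j,n-k)\}.
\]

Let $k>n-j$. If $p_k<1$, condition (a) holds. If $p_k\geq1$, then $l<m<j$, so $N_{k-1}=N_k+1$ and $p_{k-1}>p_k$. In this case (b) holds for any $p\in(p_k,p_{k-1})$. This proves (i). When $j=n$ we have $\Gamma=\Gamma_+$, and by Hadamard's theorem every closed solution is embedded and convex. Thus (ii) follows from (i) and Lemma \ref{refl}(ii).

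Now let $1\leq k\leq n-j$ and $\alpha\geq3n$. Then $r^\alpha\psi_k(r)$ tends to $\big(\binom mj/\binom ml\big)^{\alpha/(j-l)}$, and the same holds for $\psi_{k-1}$ with $m+1$ in place of $m$. The ratio of the second limit to the first is
\[
\left(\frac{m+1-l}{m+1-j}\right)^{\frac\alpha{j-l}}>e^{\frac{\alpha}{m+1-l}}\geq e^3>C(6)\geq C(\alpha).
\]
So (b) holds with $p=\alpha$. Together with (i), this proves (iii).
\end{proof}

\section{Classification for speeds of degree one}

In this section $F$ is homogeneous of degree one, so that any dilation of a solution is a solution with the same time variable. We call a dimension $k$ \emph{admissible} if the vector $(1,\dots,1,0,\dots,0)$ with $k$ zeros belongs to $\Gamma$. In this case $k\leq n-1$, and we set $c_k=F_k(1,0)$. The radius of a cylinder $\mathbb S^{n-k}\times\R^k$ moving by \eqref{flow} is proportional to $e^{t/c_k}$. For the existence part only, we shall assume that
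\begin{equation}\label{conc}
\begin{gathered}
F\text{ is concave, and extends continuously by zero to }\partial\Gamma,\\
\lambda\mapsto 1/F(\lambda_1^{-1},\dots,\lambda_n^{-1})\text{ is concave on }\Gamma_+ .
\end{gathered}
\end{equation}

\begin{defin}
Let $K\subset\R^{n+1}$ be a nonempty compact convex set, and let $d(x)$ be the distance from $x\in K^\circ$ to the relative boundary $\partial K$. A \emph{profile} on $K$ is a concave function $f:K^\circ\to(0,\infty)$ such that
\begin{equation}\label{steep}
\frac{f(x)}{d(x)}\to\infty\qquad\text{as }d(x)\to0 .
\end{equation}
If $K$ is a point, a profile is just a positive number.
\end{defin}

\begin{rmks*}~
\begin{enumerate}
\item On $K=[-1,1]$ the functions $1$ and $\sqrt{1-x^2}$ are profiles, while $1-x^2$ is not. By the theorem below, solutions of the inverse mean curvature flow can come out of a segment in the shape of a thin rod or of a thin ellipsoid, but not of a spindle with conical tips.
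\item A translation in time multiplies the limit \eqref{limit} by a constant. Thus, when $\dim K\geq1$, the family of solutions obtained below remains infinite-dimensional modulo similarities and time translations.
\end{enumerate}
\end{rmks*}

\begin{thm}\label{classif}
Let $F$ satisfy \eqref{hyp} and be homogeneous of degree one. Let $K$ be a nonempty compact convex set of admissible dimension $k$.
\begin{enumerate}
\item[\emph{(i)}] For every convex ancient solution with core $K$, the limit
\begin{equation}\label{limit}
f(x)=\lim_{t\to-\infty}e^{-t/c_k}\rho(x,t)
\end{equation}
exists locally uniformly in $K^\circ$ and is a profile on $K$.
\item[\emph{(ii)}] Two convex ancient solutions with core $K$ and the same profile coincide as long as both are defined.
\item[\emph{(iii)}] If \eqref{conc} holds, every profile on $K$ arises from a smooth convex solution with core $K$, defined for all $t\in\R$.
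\end{enumerate}
\end{thm}

It is well known that the speeds \eqref{quot} with $\alpha=1$ satisfy \eqref{conc}, see e.g.\ \cite{An}. Their admissible dimensions are $0,\dots,n-j$, and Corollary \ref{cor1}(i) excludes all the others. Theorem \ref{classif} therefore gives a complete list.

\begin{cor}\label{cor2}
Let $F=(\sigma_j/\sigma_l)^{1/(j-l)}$ with $0\leq l<j\leq n$; for instance $F=H$, where $j=1$. Every convex ancient solution of \eqref{flow} extends to all $t\in\R$. The map $\{M_t\}\mapsto(K,f)$ is a bijection between these solutions and the pairs formed by a nonempty compact convex set $K\subset\R^{n+1}$ with $\dim K\leq n-j$ and a profile $f$ on $K$.
\end{cor}

For $k=0$, Theorem \ref{classif} follows at once from Lemma \ref{refl}(ii). From now on we fix an admissible $k\geq1$ and write $c=c_k$. The following two-sided estimate is used both to find the limit \eqref{limit} and to prescribe it.

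\begin{lem}\label{two}
There is a constant $\Lambda\geq1$, depending only on $F$, with the following property. Consider a convex $O(m+1)$-invariant solution on $[s,t]$, let $B_d(x)\subset D_s$, and set $w(x,t)=e^{2t/c}\rho(x,t)^{-2}$. Then, for all $\varepsilon\in(0,1)$,
\begin{align}
w(x,s)+\frac{e^{2s/c}}{d^2}&\leq w(x,t)+\frac{e^{2t/c}}{d^2},\label{w1}\\
w(x,t)&\leq\frac{w(x,s)}{(1-\varepsilon)^2}+\frac{\Lambda e^{2t/c}}{\varepsilon^2d^2}.\label{w2}
\end{align}
\end{lem}

\begin{proof}
Since $\rho$ is positive and concave on $B_d(x)$, we have $|D\rho|\leq\rho/d$ at $x$. By \eqref{rhoeq} and $\kappa_i\geq0$, at this point
\[
\rho_t\leq\frac{\rho v^2}c\leq\frac\rho c\Big(1+\frac{\rho^2}{d^2}\Big).
\]
This says that $e^{2t/c}(\rho^{-2}+d^{-2})$ is nondecreasing, which is \eqref{w1}.

The function $z\mapsto1/F_k(1,2z)$ is positive and smooth on $[0,\infty)$, with value $1/c$ at $0$. So there is $\Lambda\geq1$ such that
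\begin{equation}\label{Lam}
\frac1{F_k(1,2z)}>\frac{1-\Lambda z}c\qquad\text{for all }z>0 .
\end{equation}
Let $\delta=\varepsilon d$ and $u_0=(1-\varepsilon)\rho(x,s)$. By concavity, $\rho(\cdot,s)\geq u_0$ on $\overline B_\delta(x)$. For $\tau\in[s,t]$ define $u(\tau)>0$ by
\[
u^{-2}=u_0^{-2}e^{-2(\tau-s)/c}+\Lambda\delta^{-2},\qquad\text{so that}\quad\frac{u'}u=\frac{1-\Lambda u^2/\delta^2}c .
\]
The function $b(x',\tau)=u(\tau)(1-|x'-x|^2/\delta^2)$ is less than $\rho$ on the parabolic boundary of $B_\delta(x)\times[s,t]$. At a first point where $\rho=b$, we would have $\rho\leq u$, $D^2\rho\geq-2u\delta^{-2}I$ and $\rho_t\leq\rho u'/u$. But \eqref{lower}, homogeneity and \eqref{Lam} give there
\[
\rho_t\geq\frac{\rho}{F_k(1,2u\rho/\delta^2)}\geq\frac\rho{F_k(1,2u^2/\delta^2)}>\rho\,\frac{u'}u .
\]
Hence there is no such point, and $\rho(x,t)>u(t)$. This gives \eqref{w2}.
\end{proof}

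The solutions in (iii) will be limits of solutions of the Cauchy problem, which are provided by the following result.

\begin{thm}[Urbas \cite{U1}]\label{urbas}
Let $F$ be homogeneous of degree one and satisfy \eqref{hyp} on $\Gamma_+$. Suppose that $F$ and $1/F(\lambda_1^{-1},\dots,\lambda_n^{-1})$ are both concave on $\Gamma_+$. Then every smooth, closed, uniformly convex hypersurface is the initial value of a smooth solution of \eqref{flow}, which exists and is uniformly convex for all later times.
\end{thm}

Our initial data will collapse onto $K$, so we need estimates which do not depend on their curvature. The first one below is of Pogorelov type, with the third order terms treated as in \cite{SUW}. The second is a version of an estimate of Huisken and Ilmanen \cite{HI2} for $F=H$, which was reproved by the maximum principle in \cite{CD}.

\begin{lem}\label{curv}
Assume \eqref{conc}, and consider a uniformly convex solution on $[s,T]$.
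\begin{enumerate}
\item[\emph{(i)}] The principal curvatures at $X\in M_T$ are at most $3/\dist(X,\Omega_s)$.
\item[\emph{(ii)}] If $s\leq T-1$, $B_{r_1}(0)\subset\Omega_{T-1}$ and $\Omega_T\subset B_{r_2}(0)$, then on $M_T$ the function $F$ is bounded below by a positive constant depending only on $r_1$, $r_2$ and $c_0=F(1,\dots,1)$.
\end{enumerate}
\end{lem}

\begin{proof}
We regard $F$ as a function of the second fundamental form $h_{ab}$, and compute at a point in an orthonormal frame of principal directions, with $\lambda_1$ the largest curvature. Let $\cL=\partial_t-F^{-2}\dot F^{ab}\nabla_a\nabla_b$, $P=F^{-2}\sum_i\dot F^i\lambda_i^2$ and $u=\la\varphi,\nu\ra$. For a constant vector $e$, the standard evolution equations (see e.g.\ \cite{Ge}) read
\begin{gather*}
\cL F^{-1}=PF^{-1},\qquad\cL u=Pu,\qquad \cL\la\varphi,e\ra=\frac{2\la\nu,e\ra}F,\qquad\cL|\varphi|^2=\frac{4u}F-\frac{2\sum_i\dot F^i}{F^2},\\
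\cL h^1_1=\frac{\ddot F(\nabla_1h,\nabla_1h)}{F^2}-\frac{2(\nabla_1F)^2}{F^3}+P\lambda_1-\frac{2\lambda_1^2}F .
\end{gather*}
We write $\|\xi\|^2=F^{-2}\sum_i\dot F^i\xi_i^2$, so that $\cL\log g=\cL g/g+\|\nabla\log g\|^2$ for $g>0$.

(i) Choose an affine function $\eta$ on $\R^{n+1}$, with unit gradient, such that $\eta\leq0$ on $\Omega_s$ and $\eta(X)=\dist(X,\Omega_s)$. The product of $\eta$ and the largest principal curvature attains a positive maximum on $M\times[s,T]$ at some time later than $s$. In normal coordinates at that point, $\eta h_{11}/g_{11}$ has the same local maximum, and $h_{11}/g_{11}$ satisfies there the equation for $h^1_1$. In particular, $\xi_i:=\nabla_ih_{11}/\lambda_1=-\nabla_i\eta/\eta$, so that $|\xi|\leq1/\eta$. We use the formula (see \cite{An})
\[
\ddot F(B,B)=\sum_{a,b}\frac{\partial^2F}{\partial\lambda_a\partial\lambda_b}B_{aa}B_{bb}+2\sum_{a<b}\frac{\dot F^a-\dot F^b}{\lambda_a-\lambda_b}B_{ab}^2,
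\]
read as a limit when $\lambda_a=\lambda_b$. By concavity, the first sum and each term of the second are nonpositive, and $\dot F^i\geq\dot F^1$. Since $0\leq\lambda_1-\lambda_i\leq\lambda_1$, and $\nabla_1h_{1i}=\lambda_1\xi_i$ by the Codazzi equations, we obtain
\[
\ddot F(\nabla_1h,\nabla_1h)\leq-2\lambda_1\sum_i(\dot F^i-\dot F^1)\xi_i^2 .
\]
Euler's identity gives $P\leq\lambda_1/F$ and $\dot F^1\leq F/\lambda_1$. Therefore, at the maximum,
\begin{align*}
0\leq\cL\log(\eta h^1_1)&\leq\frac2{F\eta}-\frac{\lambda_1}F-\frac2{F^2}\sum_i(\dot F^i-\dot F^1)\xi_i^2+2\|\xi\|^2\\
&\leq\frac1F\left(\frac2\eta-\lambda_1+\frac2{\lambda_1\eta^2}\right).
\end{align*}
Hence $\eta\lambda_1\leq1+\sqrt3<3$.

(ii) Let $\zeta=2r_2^2-|\varphi|^2$ and $\tau=t-T+1$, and consider a maximum point of $Q=\tau/(Fu\zeta)$ on $M\times[T-1,T]$. There $\tau>0$ and $\nabla\log F^{-1}=\nabla\log u+\nabla\log\zeta$, so that
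\begin{align*}
0\leq\cL\log Q&=\frac1\tau+\|\nabla\log F^{-1}\|^2-\|\nabla\log u\|^2-\|\nabla\log\zeta\|^2+\frac{\cL|\varphi|^2}\zeta\\
&=\frac1\tau+\frac2{F^2u\zeta}\sum_i\dot F^i\,\nabla_iu\,\nabla_i\zeta+\frac{\cL|\varphi|^2}\zeta .
\end{align*}
We have $\nabla_iu\,\nabla_i\zeta=-2\lambda_i\la\varphi,e_i\ra^2\leq0$, where $e_i$ is the $i$-th principal direction. Also, $\sum_i\dot F^i\geq c_0$ by concavity and homogeneity. Multiplying by $\tau^2\zeta$, we find that $z=\tau/F$ satisfies $2c_0z^2\leq4r_2z+2r_2^2$ at the maximum point. Since $r_1\leq u\leq r_2$ and $r_2^2\leq\zeta\leq2r_2^2$, this bounds $Q$, and hence $1/F$ on $M_T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classif}]
(i) Let $x\in K^\circ$, and apply Lemma \ref{two} with $d=d(x)$. By \eqref{w1}, $w(x,s)$ has a finite limit $w_\infty(x)\geq0$ as $s\to-\infty$. If this limit were zero, \eqref{w2} with $\varepsilon=1/2$ would give $\rho(x,t)^{-2}\leq4\Lambda/d^2$ for all $t$, whereas $\rho(x,t)\to0$ as $t\to-\infty$. So the limit $f=w_\infty^{-1/2}$ in \eqref{limit} exists and is positive and finite. As the functions $\rho(\cdot,t)$ are concave, $f$ is concave and the convergence is locally uniform.

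Letting $s\to-\infty$ in \eqref{w1}, we also find
\[
\frac{d(x)^2}{f(x)^2}\leq e^{2t/c}\left(\frac{d(x)^2}{\rho(x,t)^2}+1\right).
\]
For fixed $t$, the function $\rho(\cdot,t)$ has a positive minimum on $K$. Hence $\limsup_{d\to0}d^2/f^2\leq e^{2t/c}$. Since $t$ is arbitrary, \eqref{steep} follows.

\medskip
(ii) Let $\Omega_t$ and $\Omega'_t$ be two solutions with core $K$ and profile $f$, and fix $\mu\in(0,1)$. Recall that $0\in K^\circ$. Uniformly for $x$ in the compact set $\mu K\subset K^\circ$,
\[
\lim_{t\to-\infty}e^{-t/c}\big(\rho(\mu x,t)-\mu\rho'(x,t)\big)=f(\mu x)-\mu f(x)\geq(1-\mu)f(0)>0 .
\]
So for all sufficiently negative $t$ we have $\mu\rho'(x,t)<\rho(\mu x,t)$ on $\mu K$, and also $D'_t\subset\mu^{-1}K$. For such $t$, let $(x,y)\in\mu^2\Omega'_t\subset\Omega'_t$. Then $x\in\mu K$ and $|y|<\rho'(x,t)$, and therefore $\mu(x,y)\in\Omega_t$. Thus $\mu^3\Omega'_t\subset\Omega_t$ for all sufficiently negative $t$. Since $\mu^3\Omega_t'$ is a solution, Lemma \ref{refl}(i) extends this inclusion to all $t$. We conclude by letting $\mu\to1$ and exchanging the two solutions.

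\medskip
(iii) Let $f$ be a profile on $K$, with coordinates and constants as in \eqref{radii}. By concavity $S=\sup f$ is finite. For $i=1,2,\dots$ let $C_i$ be the closure of
\[
\{(x,y):\ x\in K^\circ,\ |y|<e^{-i/c}f(x)\}.
\]
This is a convex body with the origin in its interior. Choose a smooth, uniformly convex open domain $\Omega^i$ with $C_i\subset\Omega^i\subset(1+1/i)C_i$. After averaging its support function over $O(m+1)$, we may assume that it is invariant under this group. Let $\Omega^i_t$, $t\geq-i$, be the solution given by Theorem \ref{urbas} with $\Omega^i_{-i}=\Omega^i$. It remains invariant by Lemma \ref{refl}(i), and its radius function satisfies
\begin{equation}\label{init}
e^{i/c}\rho^i(x,-i)\to f(x)\qquad\text{as }i\to\infty,\text{ for all }x\in K^\circ .
\end{equation}

\emph{Outer bound.} We claim that for every $\varepsilon>0$ there is a time $t_\varepsilon$ such that
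\begin{equation}\label{outer}
\Omega^i_t\subset\{\dist(\cdot,K)\leq2\varepsilon\}\qquad\text{for }i\geq2R/\varepsilon\text{ and }-i\leq t\leq t_\varepsilon .
\end{equation}
Let $A=5S/\varepsilon$ and $a(t)=(A^{-2}e^{-2t/c}-2)^{-1/2}$, so that $a'=a(1+2a^2)/c$ and $a\geq Ae^{t/c}$. Choose $t_\varepsilon$ such that $a$ is defined and $2(R+\varepsilon)a\leq\varepsilon$ on $(-\infty,t_\varepsilon]$. For a unit vector $\xi\in\R^k$, consider the cones
\[
W_t=\{(x,y):\ |y|<a(t)\ell(x)\},\qquad\ell(x)=\max_K\la\cdot,\xi\ra+\varepsilon-\la x,\xi\ra .
\]
If $i\geq2R/\varepsilon$, then on $\overline{\Omega^i}$ we have $\ell\geq\varepsilon/2$ and $|y|\leq2Se^{-i/c}$. Hence $\overline{\Omega^i}\subset W_{-i}$.

Suppose that $M^i_t$ touches $\partial W_t$ at a first time $t\leq t_\varepsilon$. The contact point is not on the edge $\{y=0,\ \ell=0\}$, because $\Omega^i_t$ contains a tangent ball at each boundary point, and no ball inside $W_t$ reaches the edge. Away from the edge, with $v=\sqrt{1+a^2}$, the cone has $m$ principal curvatures equal to $1/(|y|v)$ and $k$ equal to $0$. By \eqref{contact}, the speed of $M^i_t$ at the contact point is at most $|y|v/c$. But the normal velocity of the cone is
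\[
\frac{a'\ell}v=\frac{|y|(1+2a^2)}{cv}>\frac{|y|v}c,
\]
which contradicts \eqref{contact}. So $\Omega^i_t\subset W_t$ for every $\xi$. On $\Omega^i_t$ this implies first that $\dist(x,K)\leq\varepsilon$, and then that $|y|\leq2(R+\varepsilon)a\leq\varepsilon$. This proves \eqref{outer}.

By comparison with spheres, it also follows that the sets $\Omega^i_t$ are bounded uniformly in $i$ on every bounded time interval.

\emph{Inner bound.} We claim that for every $t\in\R$ there is $r(t)>0$ such that
\begin{equation}\label{inner}
\Omega^i_t\supset\{\dist(\cdot,K)<r(t)\}\qquad\text{for all large }i .
\end{equation}
This is where \eqref{steep} is needed. Set
\[
\beta=\frac{\delta_0}{2R\sqrt{5\Lambda}}<1,\qquad t'=t-c_0\log\frac2\beta .
\]
Let $x_0\in\partial K$ and $x=(1-\tau)x_0$ with $0<\tau<1$. By convexity, $d(x)\geq\tau\delta_0\geq\delta_0|x-x_0|/R$. From \eqref{w2} with $s=-i$ and $\varepsilon=1/2$, and from \eqref{init}, we obtain
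\[
\limsup_{i\to\infty}\frac1{\rho^i(x,t')^2}\leq\frac{4e^{-2t'/c}}{f(x)^2}+\frac{4\Lambda}{d(x)^2}.
\]
By \eqref{steep} we can fix $\tau$ so small that the right hand side is less than $5\Lambda/d(x)^2$. Then, for large $i$, the convex set $\Omega^i_{t'}$ contains two discs centered at $(x,0)$: one of radius $d(x)$ in the $x$ variables, and one of radius $d(x)/\sqrt{5\Lambda}$ in the $y$ variables. It therefore contains the ball of $\R^{n+1}$ with the same center and radius $d(x)/(2\sqrt{5\Lambda})\geq\beta|x-x_0|$.

Between the times $t'$ and $t$, the flow multiplies the radius of a sphere by $2/\beta$. Hence, for large $i$, $\Omega^i_t$ contains the open ball of center $(x,0)$ and radius $2|x-x_0|$, which is a neighbourhood of $(x_0,0)$. Finitely many such balls cover $\partial K$, and the convex hull of their union is a neighbourhood of $K$. This proves \eqref{inner}.

\emph{Passage to the limit.} Fix an interval $[t_1,t_2]$ and let $r=r(t_1-1)$. For large $i$ the initial domain $\Omega^i$ lies within distance $r/2$ of $K$. So $\dist(M^i_t,\Omega^i)\geq r/2$ for $t\in[t_1,t_2]$, by \eqref{inner}. By Lemma \ref{curv}, on this interval the principal curvatures of $M^i_t$ lie in $[0,6/r]$, and $F$ has a positive lower bound independent of $i$. Since $F$ vanishes on $\partial\Gamma$, the curvatures stay in a fixed compact subset of $\Gamma$.

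Write $M^i_t$ as the radial graph of a function $\varrho^i(\cdot,t)$ on $\mathbb S^n$. These functions are uniformly bounded away from $0$, and they are uniformly bounded together with their time derivatives and their first and second space derivatives. They solve
\[
\varrho_t=\frac{\sqrt{1+|\nabla\log\varrho|^2}}{F}.
\]
Along our solutions this equation is uniformly parabolic. Its right hand side is convex in $\nabla^2\varrho$, because $F$ is positive and concave. Krylov's interior $C^{2,\alpha}$ estimate \cite{Kr} and the Schauder estimates then bound all derivatives of $\varrho^i$ on compact subsets of $\mathbb S^n\times(t_1,t_2]$. A diagonal subsequence converges smoothly to a convex, $O(m+1)$-invariant family $\Omega_t$, $t\in\R$, which solves \eqref{flow} after a tangential reparametrization.

By \eqref{outer} and \eqref{inner}, the core of this solution is $K$. Finally, we apply Lemma \ref{two} to $\Omega^i_t$ with $s=-i$, and pass to the limit using \eqref{init}. For $x\in K^\circ$ and $\varepsilon\in(0,1)$ this gives
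\[
\frac1{f(x)^2}-\frac{e^{2t/c}}{d(x)^2}\leq\frac{e^{2t/c}}{\rho(x,t)^2}\leq\frac1{(1-\varepsilon)^2f(x)^2}+\frac{\Lambda e^{2t/c}}{\varepsilon^2d(x)^2}.
\]
Letting $t\to-\infty$ and then $\varepsilon\to0$, we see that the profile of the solution is $f$.
\end{proof}

\end{document}
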